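\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{open}[theorem]{Open Question}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\perm}{perm}
\DeclareMathOperator{\HC}{HC}
\DeclareMathOperator{\PM}{PM}
\DeclareMathOperator{\xc}{xc}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Id}{Id}
\newcommand{\rkpsd}{\rk_{\mathrm{psd}}}
\newcommand{\cross}{\mathrm{cr}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bound}{\exp\bigl(\Omega((n/\log n)^{1/3})\bigr)}

\title{Monotone Reduction Lower Bounds from\\
Monotone Linear Programming Lower Bounds}
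\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a monotone linear program deciding whether an $n$-vertex graph has a perfect matching needs $\bound$ inequalities, however large its coefficients. To our knowledge this is the first superpolynomial lower bound for an explicit function in this model. Such a bound was asked for by de Oliveira Oliveira and Pudl\'ak and by Hrube\v{s}. We then strengthen Grochow's theorem (Theory of Computing, 2017) that the Hamiltonian cycle and perfect matching polynomials are not small monotone projections of the permanent.
\begin{enumerate}
\item Even as \emph{Boolean functions}, Hamiltonicity and perfect matching require size $\bound$ in monotone circuits of \emph{any depth} with permanent gates. So general matching has no polynomial-size monotone reduction to bipartite matching.
\item For projections, and for circuits of bounded depth, the bound for these Boolean functions improves to $2^{\Omega(n)}$. This part, and only this part, relies on a recent preprint of OpenAI on positive semidefinite rank.
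\end{enumerate}
\end{abstract}

\section{Introduction}\label{sec:intro}

The permanent, the Hamiltonian cycle polynomial and the perfect matching polynomial,
\[
\perm_m=\sum_{\sigma\in S_m}\prod_{i}x_{i,\sigma(i)},\qquad
\HC_n=\sum_{n\text{-cycles }\sigma}\prod_{i}x_{i,\sigma(i)},\qquad
\PM_n=\sum_{\substack{M\text{ perfect}\\ \text{matching of }K_n}}\ \prod_{e\in M}x_e,
\]
look much alike. With OR and AND in place of $+$ and $\times$, they decide whether a bipartite graph has a perfect matching, whether a directed graph is Hamiltonian, and whether a general graph has a perfect matching. The first and last problems are both in $\mathsf P$, but algorithms for the last must cope with odd cycles. One way to ask whether this difference is real is to look for a monotone reduction to the bipartite case.

Prompted by a question of Jukna, Grochow~\cite{Gro} proved that $\HC_n$ and $\PM_n$ are not monotone projections of $\perm_m$ unless $m\ge 2^{\Omega(n)}$. He showed that a projection gives an extended formulation of the Newton polytope, and applied the lower bounds of Fiorini et al.~\cite{FMPTW} and Rothvoss~\cite{Rot}. Newton polytopes have since been used in related ways in~\cite{MS,HY}. The argument needs an identity of \emph{formal polynomials}: a Boolean reduction may introduce redundant monomials, and these change the Newton polytope. Grochow~\cite[Section~5]{Gro} asked whether the theorem holds for Boolean functions, whether it holds when the two polynomials need only agree on $0/1$ inputs, and whether it holds for monotone circuits with permanent gates in place of projections. We prove exponential lower bounds for $\HC$ and $\PM$ in all three settings.

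The model that covers all three is the \emph{monotone linear program} of de Oliveira Oliveira and Pudl\'ak~\cite{OP}, whose size Hrube\v{s}~\cite{Hru} studied as monotone separation complexity. Such programs compute bipartite matching, are closed under composition, and simulate monotone circuits and real monotone span programs~\cite{OP}. They also give interpolation for Sherali--Adams proofs~\cite{FGGR}. Finding an explicit function that is hard for them is \cite[Open Problem~1]{OP} and \cite[Open Problem~3]{Hru}; see Part~\cite{Part} for a recent account. For matching, one has to bound the non-negative rank of the matrix
\[
|M\cap\delta(U)|-\eps\qquad(U\text{ an odd vertex set},\ M\text{ a perfect matching})
\]
for \emph{every} $\eps>0$, although at $\eps=0$ it is less than $n^2$. Rothvoss~\cite{Rot} treated $\eps=1$, Braun and Pokutta~\cite{BP} every fixed $\eps$, and Part~\cite{Part} the range $\eps\ge C\log\log n/\log n$. A preprint of OpenAI~\cite{OAI} gives an exponential bound on the positive semidefinite rank for each fixed $\eps\in(0,1)$. Our Main Lemma gives the bound $\bound$ with no restriction on $\eps$. The same bound follows for monotone linear programs (Theorem~\ref{thm:lp}) and for monotone circuits with permanent gates (Theorem~\ref{thm:circuit}).

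A reduction of size $S$ and depth $h$ only calls for $\eps=S^{-h}$. We show separately that making $\eps$ exponentially small has a limited effect on positive semidefinite rank. Together with~\cite{OAI}, this gives $S^h\ge2^{\Omega(n)}$ (Theorem~\ref{thm:proj}). So for projections Grochow's exponent carries over to Boolean functions.

\begin{remark}[On ordinary monotone circuits]
Cavalar, G\"o\"os, Riazanov, Sofronova and Sokolov~\cite{CGRSS} proved that bipartite matching needs monotone circuits of size $\exp(n^{1/3-o(1)})$, and Rao~\cite{Rao} improved this to $\exp(\Omega(\sqrt n))$. For circuits without permanent gates, Rao's bound is better than ours. Those arguments cannot allow permanent gates, since they apply to the permanent itself.
\end{remark}

The difficulty in the Main Lemma is that the terms of a non-negative factorization may differ enormously in magnitude, so that an additive error in one term swamps the others. We first rescale and restrict at random. This turns each term into a decision tree whose leaves are constant up to a small \emph{relative} error. A pseudo-distribution gives positive weight to some of the leaves. The other leaves may be huge, and we dispose of them by a rank argument, which does not see magnitudes.

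Several ingredients are borrowed. The pseudo-distribution is that of Grigoriev~\cite{Gri} and Schoenebeck~\cite{Sch}. Restricting the factors of a linear program to near-juntas is the method of Chan, Lee, Raghavendra and Steurer~\cite{CLRS}, and error terms with decaying coefficients come from Kothari, Meka and Raghavendra~\cite{KMR}. The trees are the matching decision trees of~\cite{PBI,KPW}, and the rescaling is a form of matrix scaling~\cite{Sin}. The rank argument is modelled on Pitassi and Robere's use~\cite{PR} of Razborov's rank measure~\cite{Raz}. Internally matched cells with a few terminals appear in~\cite{Rot,OAI}, and~\cite{OAI} also uses them to encode a parity system. What we believe to be new is a choice of cell states that gives matching a rank gap, and the trace estimate that combines this gap with positivity.

\section{Preliminaries}\label{sec:prelim}

In statements about matchings $n$ is even, and all statements are for sufficiently large $n$. A graph on $[n]$ is identified with its $0/1$ vector of edges. For a vertex set $U$, let $\delta(U)$ be the set of edges with exactly one end in $U$, and let $x(\delta(U))=\sum_{e\in\delta(U)}x_e$. When $|U|$ is odd, the graph $G_U$ consisting of all edges outside $\delta(U)$ has no perfect matching. We write $\cross$ for the matrix $\cross(U,M)=|M\cap\delta(U)|$, indexed by odd sets and perfect matchings. Polynomials are applied to it entrywise.

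For a polyhedron $P$, we have $\xc(P)\le s$ if $P$ is an affine image of a polyhedron defined by $s$ inequalities and any number of equations. We use the easy direction of Yannakakis's theorem~\cite{Yan}:
\begin{itemize}
\item[(Y)] If $\xc(P)\le s$, there are $s+1$ non-negative functions on $P$ such that every affine function that is non-negative on $P$ is, on $P$, a non-negative combination of them.
\end{itemize}
Indeed, take the constant $1$ and the $s$ slacks at a chosen preimage of each point, and apply Farkas's lemma.

\begin{definition}
A polyhedron $P$ is \emph{separating} if it contains every perfect matching of $K_n$, and no $x\in P$ satisfies $x\le G_U$ coordinatewise for an odd set $U$.
\end{definition}

A \emph{monotone linear program} of size $s$ is a system $Ay\le b+Bx$ of $s$ inequalities with real coefficients and $B\ge0$. It accepts $x$ if some real vector $y$ satisfies the system. These are, up to a polynomial change in size, the weak gates of~\cite{OP}. The accepted real vectors form an upward closed polyhedron with $\xc\le s$. If the program computes the Boolean function $\PM_n$, this polyhedron is separating.

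A \emph{monotone circuit with permanent gates} has variables and the constants $0,1$ as inputs. It has AND and OR gates of any fan-in, and gates that output the Boolean permanent of a square array of wires of any dimension. Its \emph{size} is its number of wires. A monotone projection of $\perm_m$ is such a circuit, of depth $1$ and size $m^2$.

The non-negative rank $\rk_+A$ is the least number of non-negative rank-one matrices with sum $A$. The positive semidefinite rank $\rkpsd A$ is the least $m$ such that $A_{ij}=\Tr(X_iY_j)$ for real positive semidefinite $m\times m$ matrices $X_i,Y_j$. It is at most $\rk_+A$, is subadditive, is submultiplicative under the entrywise product $\circ$, and satisfies $\rkpsd(A\circ A)\le\rk A$ for every real matrix $A$~\cite{FGPRT}.

Finally, if $t\ge2$ and $X_1,X_2,\dots$ are martingale differences, then~\cite{Rio}
\begin{equation}\label{eq:rio}
\Bigl\|\sum_iX_i\Bigr\|_t^2\le(t-1)\sum_i\|X_i\|_t^2 .
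\end{equation}

\section{Main lemma}\label{sec:main}

\begin{lemma}[Main Lemma]\label{lem:main}
Suppose that, for all odd sets $U$ and all perfect matchings $M$ of $K_n$,
\begin{equation}\label{eq:main}
1+\sum_{j=1}^sa_j(U)\,b_j(M)=\sum_{e\in M\cap\delta(U)}c_e(U),
\end{equation}
where the $a_j$ and $b_j$ are non-negative and the $c_e$ are arbitrary real functions. Then $s\ge\bound$. In particular, $\min_{0<\eps\le1}\rk_+(\cross-\eps)\ge\bound$.
\end{lemma}

The last assertion is the case $c_e=1/\eps$. Sections~\ref{sec:parity}--\ref{sec:rank} rule out a special kind of identity on a small graph. Sections~\ref{sec:restrict} and~\ref{sec:finish} derive such an identity from~\eqref{eq:main}.

\subsection{A parity system}\label{sec:parity}

There is a constant $\kappa_0>0$ such that, for every large odd $N$, some simple cubic graph $H$ on $N+1$ vertices has at least $\kappa_0|W|$ edges leaving each set $W$ of at most half its vertices~\cite{Bol}. Choose a vertex $o$ such that $H-o$ is connected, for instance a leaf of a spanning tree. Let $V$ be the set of the other $N$ vertices.

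A \emph{pattern} $\gamma$ assigns a bit $\gamma_{v,h}$ to each vertex $v$ and edge $h\ni v$ of $H$, so that the three bits at $o$ are $0$ and the triple $\gamma_v$ has odd sum for each $v\in V$. There are $4^N$ patterns. For $h=vv'$ put $\chi_h(\gamma)=(-1)^{\gamma_{v,h}+\gamma_{v',h}}$, and for $T\subseteq E(H)$ put $\chi_T=\prod_{h\in T}\chi_h$. Define
\[
\mu(\gamma)=4^{-N}\sum_{|T|<|E(H)|/3}\chi_T(\gamma).
\]
For a function $\varphi$ on patterns and $I\subseteq V$, the \emph{marginal} $\varphi_I(\gamma_I)$ is the sum of $\varphi$ over the patterns extending $\gamma_I=(\gamma_v)_{v\in I}$.

\begin{lemma}[After \cite{Gri,Sch}]\label{lem:parity}
We have $\sum_\gamma\mu(\gamma)=1$ and $\sum_\gamma|\mu(\gamma)|\le4^N$. There is a constant $0<\kappa_1\le1$ such that, with $D=\kappa_1N$, the following hold for large $N$ whenever $|I|\le D$.
\begin{enumerate}
\item[(a)] Every value of $\mu_I$ is either $0$ or at least $4^{-|I|}$.
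\item[(b)] If both ends of $h$ lie in $I\cup\{o\}$, then $\mu_I$ vanishes wherever $\chi_h=-1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $|E(H)|\le2N$, we have $|\mu|\le1$, which gives the bound $4^N$. The factor of $\chi_T$ at $v\in V$ sums to zero over the four odd triples if $T$ has one or two edges at $v$. Otherwise it is constant. Let $\mathcal L_I$ be the family of sets $T$ with zero or three edges at each vertex of $V\setminus I$; it is closed under symmetric difference. Then
\[
\mu_I=4^{-|I|}\sum_{T\in\mathcal S_I}\chi_T,\qquad\text{where }\mathcal S_I=\{T\in\mathcal L_I:|T|<|E(H)|/3\}.
\]
As $H-o$ is connected, $\mathcal L_\emptyset=\{\emptyset,E(H)\}$. Hence $\sum\mu=1$.

Given $T\in\mathcal L_I$, split $V\setminus I$ into the sets $W_0$ and $W_3$ of vertices with zero and three edges of $T$. No edge of $H$ joins these sets. So all edges leaving the smaller one end in $I\cup\{o\}$, and it has at most $3(|I|+1)/\kappa_0$ vertices. Therefore all but $3(1+3/\kappa_0)(|I|+1)$ edges of $H$ touch the larger one. For small $\kappa_1$ this number is below $|E(H)|/6$, so $|T|<|E(H)|/6$ or $|T|>5|E(H)|/6$. It follows that $\mathcal S_I$ is closed under symmetric difference. Thus $\sum_{T\in\mathcal S_I}\chi_T$ equals $|\mathcal S_I|$ where all its terms are $1$, and equals $0$ elsewhere. This gives (a). It also gives (b), because then $\{h\}\in\mathcal S_I$.
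\end{proof}

Fix an integer $r\ge5$ with $(r+1)^{\kappa_1/2}\ge256$, and put $\Lambda=4r^2\cdot8^{4/\kappa_1}$. From now on, implicit constants may depend on these.

\subsection{A small matching instance}\label{sec:small}

For $v\in V$ and each edge $h\ni v$ of $H$, take a \emph{class} $P_{v,h}$ of $2r+1$ new vertices. The three classes at $v$ form the \emph{cell} of $v$. For $h\ni o$, let $P_{o,h}$ be a single new vertex. The graph $\Gamma$ on all these vertices has an \emph{internal} edge between any two vertices in different classes of one cell. For each edge $h=vv'$ of $H$, it also has all edges between $P_{v,h}$ and $P_{v',h}$; we say that these lie \emph{over} $h$. So $\Gamma$ has $O(N)$ edges and maximum degree $\Delta=3(2r+1)$. Choose a constant $0<\kappa_2\le\kappa_1/16$ so small that, with $d=\lfloor\kappa_2N\rfloor$, the graph $\Gamma$ has at most $2^{N/2}$ edge sets of size at most $d$.

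A \emph{state} of a cell is a matching in it with exactly $r$ edges between each two of its classes. It misses one vertex in each class, called a \emph{hole}. Let $\mathcal X$ be the set of tuples $\omega=(\omega_v)_{v\in V}$ of states. Each $\omega\in\mathcal X$ determines two objects.
\begin{itemize}
\item The set $U(\omega)$ consists of the $3N$ holes. It is odd.
\item The perfect matching $M(\omega)$ of $\Gamma$ consists of the states together with, for each $h$, the edge over $h$ that joins two holes. For this purpose the three vertices at $o$ count as holes.
\end{itemize}

For $h\ni v$, let $\omega_v^h$ be $\omega_v$ together with the edge joining its two holes outside $P_{v,h}$. Write $\eta_v\sim_h\omega_v$ if $\eta_v^h=\omega_v^h$. The matching $\omega_v^h$ has $r+1$ edges between the two classes other than $P_{v,h}$, and deleting any one of them gives a state. So every $\sim_h$-class has $r+1$ members.

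Call $(\eta,\omega)\in\mathcal X^2$ \emph{compatible} if for every $v\in V$ we have $\eta_v\sim_h\omega_v$ for some $h\ni v$. For such a pair define $\gamma=\gamma(\eta,\omega)$ by letting $\gamma_{v,h}=1$ exactly when the hole of $\omega$ in $P_{v,h}$ lies in $U(\eta)$. At $v\in V$ there are two cases.
\begin{itemize}
\item If $\eta_v=\omega_v$, then $\gamma_v=111$.
\item If $\eta_v\ne\omega_v$ and $\eta_v\sim_h\omega_v$, then the holes of $\eta_v$ are the hole of $\omega_v$ in $P_{v,h}$ and the two ends of one edge of $\omega_v$. So $\gamma_v$ is the unit vector at $h$.
\end{itemize}
Thus $\gamma$ is a pattern, and in neither case does an edge of $\omega_v$ lie in $\delta(U(\eta))$. Consequently, for compatible pairs,
\begin{equation}\label{eq:cross}
\text{every edge of $M(\omega)\cap\delta(U(\eta))$ lies over some $h$ with $\chi_h(\gamma)=-1$.}
\end{equation}

Let $\nu(\gamma)$ be the number of $v\in V$ with $\gamma_v\ne111$. For $\eta\in\mathcal X$ and $f\colon\mathcal X\to\R$, put
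\[
L_\eta(f)=\sum_{\omega:\ (\eta,\omega)\text{ compatible}}\mu(\gamma)\,r^{-\nu(\gamma)}f(\omega),\qquad\gamma=\gamma(\eta,\omega).
\]
Given $\eta_v$, the triple $111$ arises from one state $\omega_v$, and each unit vector from $r$ states. So $|L_\eta(f)|\le4^N\max|f|$. Also, if $f$ depends only on the cells in $I$, the same formula holds with the sum over states of those cells and with $\mu_I$ in place of $\mu$. By Lemma~\ref{lem:parity},
\begin{equation}\label{eq:pos}
L_\eta(f)\ge0\quad\text{if $f\ge0$ depends on at most $D$ cells.}
\end{equation}

For a set $\alpha$ of edges of $\Gamma$, let $x^\alpha(\omega)=\one[\alpha\subseteq M(\omega)]$. This depends only on the set $I(\alpha)\subseteq V$ of cells that $\alpha$ touches, and $|I(\alpha)|\le2|\alpha|$. Suppose $|\alpha|\le d$. Call $\alpha$ \emph{live} for $\eta$ if some $\omega$ compatible with $\eta$ has $x^\alpha(\omega)=1$ and $\mu_{I(\alpha)}(\gamma(\eta,\omega)_{I(\alpha)})\ne0$. Otherwise call it \emph{dead} for $\eta$. The empty set is always live. By Lemma~\ref{lem:parity}(a),
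\begin{equation}\label{eq:live}
L_\eta(x^\alpha)\ge(4r)^{-2d}\quad\text{if $\alpha$ is live for $\eta$.}
\end{equation}
By~\eqref{eq:cross} and Lemma~\ref{lem:parity}(b), $\{e\}$ is dead for $\eta$ whenever $e\in\delta(U(\eta))$.

\subsection{The rank argument}\label{sec:rank}

\begin{definition}
A \emph{flat term} with \emph{core} $\alpha$ is a function on $\mathcal X$ of the form
\[
x^\alpha\Bigl(1+\sum_{F\ne\emptyset}\xi_Fx^F\Bigr),\qquad\text{where }|\alpha|\le d\text{ and }\sum_{F\neq\emptyset}\Lambda^{|F|}|\xi_F|\le\tfrac12 .
\]
Here $F$ ranges over sets of edges of $\Gamma$.
\end{definition}

\begin{lemma}\label{lem:rank}
For large odd $N$, there is no identity
\begin{equation}\label{eq:small}
\sum_{i=1}^ma_i(\eta)f_i(\omega)=\sum_{e\in M(\omega)\cap\delta(U(\eta))}c_e(\eta)\,g(\omega)\qquad(\eta,\omega\in\mathcal X)
\end{equation}
in which $m\le2^N$, the $f_i$ are flat terms, the $a_i$ are non-negative, $f_1$ has empty core, and $a_1$ is strictly positive. The real functions $c_e$ and $g$ are arbitrary.
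\end{lemma}

\begin{proof}
Suppose there is one. Call $i$ live for $\eta$ if the core of $f_i$ is. Since $i=1$ is always live, we may scale each row $\eta$ so that $\sum_{i\text{ live}}a_i(\eta)=1$. Put
\[
\Phi(\eta,\omega)=\sum_{i\text{ live for }\eta}a_i(\eta)f_i(\omega).
\]
Moving the other terms of~\eqref{eq:small} to the right shows that $\Phi$ is a sum of at most $m+|E(\Gamma)|\le2^{N+1}$ matrices $a(\eta)b(\omega)$ with the following property:
\begin{itemize}
\item[$(*)$] For some $\alpha$ with $|\alpha|\le d$, we have $a(\eta)\ne0$ only if $\alpha$ is dead for $\eta$, and $b(\omega)\ne0$ only if $x^\alpha(\omega)=1$.
\end{itemize}

\emph{Matrices on one cell.} Let $J_h$ be the $0/1$ matrix of the relation $\sim_h$ on the states of a cell. Its eigenvalues are $0$ and $r+1$, and its rank is a $1/(r+1)$ fraction of its dimension. Let $Q$ be the orthogonal projection onto the common kernel of the three matrices $J_h$.

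Permuting vertices within classes acts transitively on the states. This action preserves each $\sim_h$, so it commutes with $Q$. Hence all diagonal entries of $Q$ equal one number $\tau$, and taking the trace gives $\tau\ge1-3/(r+1)\ge1/2$. The stabilizer of a state acts transitively on the other $r$ members of its $\sim_h$-class. Since $J_hQ=0$, it follows that
\begin{equation}\label{eq:Q}
Q(\eta_v,\omega_v)=-\tau/r\quad\text{for distinct states }\eta_v\sim_h\omega_v .
\end{equation}
Put $B_{\gamma_v}=\Id$ if $\gamma_v=111$, and $B_{\gamma_v}=\Id-J_h$ if $\gamma_v$ is the unit vector at $h$. In both cases $B_{\gamma_v}Q=Q$, and the operator norm satisfies $\|B_{\gamma_v}\|\le r$.

For a function $\varphi$ on patterns, define the $\mathcal X\times\mathcal X$ matrix
\[
A[\varphi]=\sum_\gamma\varphi(\gamma)\bigotimes_{v\in V}B_{\gamma_v}.
\]
Its entry at a compatible pair with pattern $\gamma$ is $(-1)^{\nu(\gamma)}\varphi(\gamma)$, and its other entries are $0$. We will estimate the trace, norm and rank of
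\[
X=(\Phi\circ A[\mu])\,Q^{\otimes N}.
\]

\emph{Trace.} By~\eqref{eq:Q} and the symmetry of $Q$, we have $\Tr X=\tau^N\sum_\eta L_\eta(\Phi(\eta,\cdot))$. Consider a flat term $f$ whose core $\alpha$ is live for $\eta$. If $|F|\le D/4$, then $\alpha\cup F$ touches at most $2d+D/2\le D$ cells. So~\eqref{eq:pos} gives $0\le L_\eta(x^{\alpha\cup F})\le L_\eta(x^\alpha)$. The sets with $|F|>D/4$ contribute to $L_\eta(f)$ at most $\frac12\cdot4^N\Lambda^{-D/4}\le\frac14(4r)^{-2d}$ in absolute value, by the choice of $\Lambda$. With~\eqref{eq:live} we get
\[
L_\eta(f)\ge\tfrac12L_\eta(x^\alpha)-\tfrac14(4r)^{-2d}\ge\tfrac14(4r)^{-2d}.
\]
Each row of $\Phi$ is a convex combination of such terms. Therefore
\begin{equation}\label{eq:trace}
\Tr X\ge\tfrac14\,2^{-N}(4r)^{-2d}\,|\mathcal X|.
\end{equation}

\emph{Norm.} For an edge set $\beta$, the diagonal matrix $\operatorname{diag}(x^\beta)$ acts as the identity on the tensor factors outside $I(\beta)$. On those factors $B_{\gamma_v}Q=Q$ has norm $1$. Hence
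\[
\|A[\mu]\operatorname{diag}(x^\beta)\,Q^{\otimes N}\|\le\sum_\gamma|\mu(\gamma)|\,r^{|I(\beta)|}\le4^Nr^{2|\beta|}.
\]
Expand each $f_i$ into monomials $x^{\alpha\cup F}$. Its coefficient in $\Phi$ multiplies the rows by numbers in $[0,1]$, which does not increase the norm. Since $\Lambda\ge r^2$, we obtain
\begin{equation}\label{eq:norm}
\|X\|\le m\cdot\tfrac32\cdot4^Nr^{2d}\le2\cdot8^Nr^{2d}.
\end{equation}

\emph{Rank.} Take a matrix $a(\eta)b(\omega)$ satisfying $(*)$. Put $I=I(\alpha)$ and $\varphi(\gamma)=\mu(\gamma)\one[\mu_I(\gamma_I)=0]$. By the definition of ``dead,'' the entrywise products of this matrix with $A[\mu]$ and with $A[\varphi]$ are equal. So they have rank at most $\rk A[\varphi]$.

Let $|S|\le D-2d$. Then $\mu_{S\cup I}$ is non-negative, so it vanishes on every extension of a zero of its marginal $\mu_I$. Hence $\varphi_S=0$. Now write $B_{\gamma_v}=\Id-J_{\gamma_v}$, where $J_{111}=0$, and expand:
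\[
A[\varphi]=\sum_{S\subseteq V}(-1)^{|S|}\sum_{\gamma_S}\varphi_S(\gamma_S)\Bigl(\bigotimes_{v\in S}J_{\gamma_v}\Bigr)\otimes\Id .
\]
At most $\sum_S3^{|S|}=4^N$ terms are non-zero. Each of them has $|S|>D-2d$, and so has rank at most $(r+1)^{2d-D}|\mathcal X|$. Summing over the pieces of $\Phi$,
\begin{equation}\label{eq:rank}
\rk X\le2\cdot8^N(r+1)^{2d-D}\,|\mathcal X|.
\end{equation}

Every square matrix satisfies $|\Tr X|\le\|X\|\rk X$. So \eqref{eq:trace}--\eqref{eq:rank} give
\[
(r+1)^D\le16\cdot128^N\bigl(4r^2(r+1)\bigr)^{2d}\le16\cdot128^N(r+1)^{D/2},
\]
using $4r^2\le(r+1)^3$ and $d\le D/16$. This contradicts $(r+1)^{D/2}\ge256^N$.
\end{proof}

\subsection{Restricting to the small instance}\label{sec:restrict}

Let $q$ be a positive integer. Replace each vertex $p$ of $\Gamma$ by a \emph{cloud} $C_p$ of $q\deg(p)$ vertices. Independently for each $p$, choose a uniformly random bijection
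\[
\pi_p\colon\{(e,\ell):e\in E(\Gamma),\ p\in e,\ \ell\in[q]\}\to C_p .
\]
Joining $\pi_p(e,\ell)$ to $\pi_{p'}(e,\ell)$ for every edge $e=pp'$ and every $\ell$ gives a perfect matching $M_\pi$ on the $2q|E(\Gamma)|$ vertices of the clouds.

A tuple $u\in\prod_pC_p$ selects a copy of $\Gamma$. For $e=pp'$ put
\[
Y_e=q\deg(p)\deg(p')\cdot\one[u_pu_{p'}\in M_\pi].
\]
For fixed $u$, this variable has mean $1$ and depends only on $\pi_p$ and $\pi_{p'}$. The \emph{restriction} of a function $b$ of $\pi$ is the function on $\mathcal X$ given by
\[
b^u(\omega)=\E_\pi\Bigl[b\prod_{e\in M(\omega)}Y_e\Bigr].
\]
Below, $u$ is uniformly random, and $V(F)$ is the set of ends of an edge set $F$. We want $b^u$ to be a non-negative combination of flat terms. The first step bounds the correlation of a bounded density with the $Y_e$.

\begin{lemma}\label{lem:level}
There is a constant $C$ with the following property. Let $\Gamma'$ be an induced subgraph of $\Gamma$ and let $t\ge2$. Let $g$ be a function of $(\pi_p)_{p\in\Gamma'}$ with $0\le g\le2^t$ and $\E g=1$. For a matching $F$ of $\Gamma'$ put $\hat g_F(u)=\E_\pi\bigl[g\prod_{e\in F}(Y_e-1)\bigr]$. Then for all $k\ge1$,
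\[
\sum_{|F|=k}\E_u|\hat g_F(u)|\le\lambda^k,\qquad\text{where }\lambda=C\sqrt{tN/q}.
\]
\end{lemma}

\begin{proof}
Fix a matching $R=\{e_1,\dots,e_m\}$ of $\Gamma'$, and put $\theta=\sqrt{32tm/q}$. Let $\sigma_F$ be any functions of $u_{V(F)}$ with values in $[-1,1]$. We claim that the function of $\pi$
\[
Z=\sum_{F\subseteq R,\ |F|=k}\E_u\Bigl[\sigma_F\prod_{e\in F}(Y_e-1)\Bigr]
\]
satisfies $\|Z\|_t\le\theta^k$. This is clear for $k=0$. For $k\ge1$, group the sets $F$ by their last edge $e_i=pp'$:
\[
Z=\sum_i\E_{u_p,u_{p'}}\bigl[(Y_{e_i}-1)\,Z_i(u_p,u_{p'})\bigr].
\]
For fixed $y,y'$, the variable $Z_i(y,y')$ is a sum of the same kind, with $k-1$ in place of $k$, that involves only $e_1,\dots,e_{i-1}$. By induction its norm is at most $\theta^{k-1}$. The $i$th summand of $Z$ equals
\[
S_i=\frac1q\sum_{\ell=1}^qZ_i\bigl(\pi_p(e_i,\ell),\pi_{p'}(e_i,\ell)\bigr)
\]
minus the mean of $S_i$ over $\pi_p,\pi_{p'}$.

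For $i=1,\dots,m$ in turn, reveal the $2q$ values $\pi_p(e_i,\ell)$ and $\pi_{p'}(e_i,\ell)$ one at a time. The Doob martingales of the $S_i$ then write $Z$ as a sum of $2qm$ martingale differences. Consider two possible outcomes of one step for $e_i$. Composing the bijection with their transposition maps one conditional distribution to the other, and changes at most two summands of $S_i$. So the difference at this step is a linear combination of the $Z_i(y,y')$ whose coefficients have total absolute value at most $4/q$. These coefficients depend only on the values revealed for $e_i$, which are independent of the $Z_i(y,y')$. Hence the difference has $L^t$ norm at most $4\theta^{k-1}/q$. By~\eqref{eq:rio},
\[
\|Z\|_t^2\le t\cdot2qm\cdot16\,\theta^{2k-2}/q^2=\theta^{2k},
\]
which proves the claim.

Take $\sigma_F$ to be the sign of $\hat g_F$. Since $\|g\|_{t/(t-1)}\le2$, H\"older's inequality gives
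\[
\sum_{F\subseteq R,\ |F|=k}\E_u|\hat g_F|=\E_\pi[gZ]\le2\theta^k .
\]
Finally, choose $R$ at random: mark each edge of $\Gamma'$ independently with probability $1/2$, and keep the marked edges that touch no other marked edge. A given matching of size $k$ lies in $R$ with probability at least $4^{-\Delta k}$. As $m=O(N)$, averaging over $R$ proves the lemma.
\end{proof}

The next lemma is a switching lemma.

\begin{lemma}\label{lem:switch}
Let $t\ge2$, and suppose that $4\Delta^2\Lambda\lambda\le1/4$, with $\lambda$ as in Lemma~\ref{lem:level}. Let $b\ge0$ be a function of $\pi$ such that, for every set $\beta$ of at most $d$ pairs of cloud vertices,
\begin{equation}\label{eq:dense}
\max_\pi\bigl(b\cdot\one[\beta\subseteq M_\pi]\bigr)\le2^t\,\E_\pi\bigl[b\cdot\one[\beta\subseteq M_\pi]\bigr].
\end{equation}
\begin{enumerate}
\item[(a)] With probability at least $1-2^{-d}$, the function $b^u$ is a non-negative combination of at most $2^{N/2}$ flat terms.
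\item[(b)] If $\E b>0$, then with probability at least $3/4$, the function $b^u$ is a positive multiple of a flat term with empty core.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\alpha$ be a matching of $\Gamma$ with $|\alpha|\le d$. Let $\mathcal E_\alpha$ be the event that $u_pu_{p'}\in M_\pi$ for all $pp'\in\alpha$, and put $m_\alpha=\E_\pi[b\mid\mathcal E_\alpha]$. If $m_\alpha>0$, put
\[
g^\alpha=\E_\pi\bigl[b\bigm|\mathcal E_\alpha,\ (\pi_p)_{p\notin V(\alpha)}\bigr]\big/m_\alpha .
\]
The event $\mathcal E_\alpha$ involves only the bijections at $V(\alpha)$, so $g^\alpha$ has mean $1$. By~\eqref{eq:dense} it is at most $2^t$. It depends on $u$ only through $u_{V(\alpha)}$. Writing $Y_e=1+(Y_e-1)$ for $e\in M(\omega)\setminus\alpha$ gives
\begin{equation}\label{eq:expand}
x^\alpha b^u=m_\alpha\,x^\alpha\Bigl(1+\sum_F\hat g^\alpha_F(u)\,x^F\Bigr).
\end{equation}
Here and below, $F$ ranges over the non-empty matchings of $\Gamma-V(\alpha)$. If $m_\alpha=0$, we set $\hat g^\alpha_F=0$, and~\eqref{eq:expand} still holds.

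Put $w(\alpha,F)=\Lambda^{|F|}|\hat g^\alpha_F(u)|$, and call $\alpha$ a \emph{leaf} if $\sum_Fw(\alpha,F)\le1/2$. For a leaf, \eqref{eq:expand} is a non-negative multiple of a flat term. By Lemma~\ref{lem:level},
\begin{equation}\label{eq:weights}
\sum_{|F|=k}\E\bigl[w(\alpha,F)\bigm|u_{V(\alpha)}\bigr]\le(\Lambda\lambda)^k .
\end{equation}
Since $\Lambda\lambda\le1/16$, Markov's inequality shows that $\emptyset$ is a leaf with probability at least $1-2/15$. This proves (b).

An \emph{$F$-child} of $\alpha$ is a matching $\alpha'\supseteq\alpha$ of $\Gamma$ that covers $V(F)$ and whose new edges all meet $V(F)$. There are at most $\Delta^{2|F|}$ of them, and each satisfies $|\alpha|<|\alpha'|\le|\alpha|+2|F|$. Every perfect matching containing $\alpha$ contains exactly one $F$-child. By downward recursion on size, call a matching $\alpha$ \emph{resolved} if $|\alpha|\le d$ and either $\alpha$ is a leaf or, for some $F$, all its $F$-children are resolved.

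Suppose $\emptyset$ is resolved. Unfolding the definition gives a set of leaves such that every $M(\omega)$ contains exactly one of them. There are at most $2^{N/2}$ leaves, by the choice of $d$. Summing~\eqref{eq:expand} over this set gives the representation in (a). So it suffices to prove
\[
\Pr\bigl[\alpha\text{ is unresolved}\bigm|u_{V(\alpha)}\bigr]\le2^{|\alpha|-d},
\]
which we do by downward induction. The bound is trivial if $|\alpha|>d$. Otherwise, an unresolved $\alpha$ has $\sum_F2w(\alpha,F)>1$, and has an unresolved $F$-child for each $F$. Hence
\[
\one[\alpha\text{ unresolved}]\le\sum_F2w(\alpha,F)\sum_{F\text{-children }\alpha'}\one[\alpha'\text{ unresolved}].
\]
For an $F$-child $\alpha'$, the weight $w(\alpha,F)$ is determined by $u_{V(\alpha')}$. Condition on $u_{V(\alpha')}$, apply the induction hypothesis, and then use~\eqref{eq:weights}. This bounds the probability by
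\[
2\sum_{k\ge1}(\Lambda\lambda)^k\Delta^{2k}\,2^{|\alpha|+2k-d}\le\tfrac23\cdot2^{|\alpha|-d}.\qedhere
\]
\end{proof}

The factors in~\eqref{eq:main} need not satisfy~\eqref{eq:dense}. The next lemma shows that a single reweighting makes all of them do so.

\begin{lemma}\label{lem:scale}
Let $g_1,\dots,g_K$ be non-negative functions on a finite set with the uniform distribution. There is a function $\rho\ge0$ with $\E\rho>0$ such that $\max(\rho g_i)\le4K^2\,\E[\rho g_i]$ for every $i$.
\end{lemma}

\begin{proof}
Start with $W$ equal to the whole set. As long as some $i$ has $0<\Pr[W\cap\operatorname{supp}g_i]<1/(2K)$, delete $\operatorname{supp}g_i$ from $W$. Each $i$ is used at most once, so at the end $\Pr[W]\ge1/2$. Replace each $g_i$ by $g_i\one_W$, and discard those that are now zero. The remaining ones have supports of probability at least $1/(2K)$. For real numbers $z_i$, define
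\[
\Psi(z)=\E\ln\Bigl(1+\sum_ie^{z_i}g_i\Bigr)-\frac1{4K^2}\sum_iz_i .
\]
Let $z^*=\max(0,\max_iz_i)$. The first term is at least $z^*/(2K)-C'$, where $C'$ does not depend on $z$. Therefore
\[
\Psi(z)\ge\frac{z^*}{4K}+\frac1{4K^2}\sum_i\max(0,-z_i)-C',
\]
and so $\Psi$ attains its minimum. At a minimizer put $\rho=\one_W/(1+\sum_ie^{z_i}g_i)$. The partial derivatives of $\Psi$ vanish there, which says that $\E[e^{z_i}\rho g_i]=1/(4K^2)$. On the other hand $e^{z_i}\rho g_i\le1$ everywhere.
\end{proof}

\subsection{Proof of the Main Lemma}\label{sec:finish}

For odd $N$ put $t=8N\log_2n$ and $q=\lceil C_1tN\rceil$, where the constant $C_1$ is large enough that $4\Delta^2\Lambda\lambda\le1/4$. Take the largest odd $N$ for which the clouds have at most $n$ vertices in total. That total is $\Theta(N^3\log n)$, so $N=\Theta((n/\log n)^{1/3})$. Place the clouds in $[n]$, and add to every $M_\pi$ one fixed perfect matching of the remaining vertices. We show that $s\ge2^{d-1}$, which proves the lemma.

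Suppose that $s<2^{d-1}$. Put $a_0=b_0=1$, and regard each $b_j$ as the function $b_j(M_\pi)$ of $\pi$. Apply Lemma~\ref{lem:scale} to the functions $b_j\cdot\one[\beta\subseteq M_\pi]$ with $0\le j\le s$ and $|\beta|\le d$. Their number is $K\le2^dn^{2d}$, so $4K^2\le2^t$. We obtain a weight $\rho$ such that every $\rho b_j$ satisfies~\eqref{eq:dense}, and $\E[\rho b_0]>0$. Since $s2^{-d}+1/4<1$, there is a tuple $u$ for which the conclusion of Lemma~\ref{lem:switch}(a) holds for $\rho b_1,\dots,\rho b_s$ and that of Lemma~\ref{lem:switch}(b) holds for $\rho b_0$. Fix such a $u$.

Given $\eta,\omega\in\mathcal X$, substitute $U_\eta=\{u_p:p\in U(\eta)\}$ and $M_\pi$ into~\eqref{eq:main}. Multiply by $\rho\prod_{e\in M(\omega)}Y_e$. Where this multiplier is non-zero, $M_\pi$ contains the copy of $M(\omega)$ on the vertices $u_p$, and that copy covers $U_\eta$. So $M_\pi\cap\delta(U_\eta)$ is exactly the copy of $M(\omega)\cap\delta(U(\eta))$. Averaging over $\pi$ gives
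\[
\sum_{j=0}^sa_j(U_\eta)\,(\rho b_j)^u(\omega)=\sum_{pp'\in M(\omega)\cap\delta(U(\eta))}c_{u_pu_{p'}}(U_\eta)\,\rho^u(\omega).
\]
The left side is a non-negative combination of at most $(s+1)2^{N/2}\le2^N$ flat terms. The term from $j=0$ has empty core and a positive coefficient. This contradicts Lemma~\ref{lem:rank}.\qed

\section{Applications}\label{sec:app}

\begin{remark}\label{rem:HC}
Each lower bound below needs to be proved only for $\PM$, by a reduction of Yannakakis~\cite{Yan}. Given a graph $G$ on $n$ vertices and $n'\ge3n$, attach a path $vv'v''$ to each vertex $v$. Put a clique on the vertices $v''$ together with $n'-3n$ further vertices. A Hamiltonian cycle must contain all these paths, so its edges in $G$ form a perfect matching. Conversely, a perfect matching of $G$ extends to a Hamiltonian cycle through the clique. Replacing each edge by two opposite arcs makes the Boolean function $\PM_n$ a monotone projection of $\HC_{n'}$.
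\end{remark}

\begin{remark}\label{rem:semiring}
Theorems~\ref{thm:circuit} and~\ref{thm:proj} also hold algebraically, over any commutative semi-ring with $1\ne0$ in which sums and products of non-zero elements are non-zero. Examples are the non-negative reals and the tropical and Boolean semi-rings. Sending every non-zero element to $1$ is a homomorphism to the Boolean semi-ring. It turns a circuit with $+$, $\times$ and permanent gates that agrees with $\PM_n$ or $\HC_n$ on all $0/1$ inputs into a Boolean circuit for the same problem, with the same size and depth. This covers the ``counting'' reductions and the monotone c-reductions of~\cite{Gro}. We say nothing about the cut polynomials treated there, which are constant as Boolean functions.
\end{remark}

\subsection{Linear programming lower bounds}

\begin{theorem}[Main Lemma + duality]\label{thm:lp}
Every separating polyhedron $P$ has $\xc(P)\ge\bound$. In particular, every monotone linear program for the Boolean function $\PM_n$ or $\HC_n$ has size $\bound$.
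\end{theorem}

\begin{proof}
Let $U$ be odd. The polyhedron $P+\R_{\ge0}^{\binom n2}$ does not contain $G_U$. So there are a vector $c=c(U)\ge0$ and a number $z=z(U)$ with $\langle c,x\rangle\ge z$ on $P$ and, after scaling, $\langle c,G_U\rangle=z-1$. For every perfect matching $M$,
\[
\sum_{e\in M\cap\delta(U)}c_e=1+\bigl(\langle c,M\rangle-z\bigr)+\sum_{e\notin\delta(U)}c_e\,\one[e\notin M].
\]
Applying (Y) to the middle term gives an identity~\eqref{eq:main} with at most $\xc(P)+n^2$ terms.
\end{proof}

\subsection{Monotone circuit lower bounds}

\begin{theorem}[Main Lemma + Birkhoff's theorem]\label{thm:circuit}
Every monotone circuit with permanent gates that computes the Boolean function $\PM_n$ or $\HC_n$ has size $\bound$.
\end{theorem}

We need the simulation of circuits by linear programs from~\cite{OP}. We include a proof in order to keep track of the depth.

\begin{lemma}\label{lem:sim}
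Suppose a monotone circuit with permanent gates, of size $S$ and depth $h$, computes $\PM_n$. Then there is a polyhedron $P$ with $\xc(P)=O(S+n^2)$ that contains every perfect matching and satisfies $x(\delta(U))\ge S^{-h}$ for all $x\in P$ and all odd $U$.
\end{lemma}

\begin{proof}
Take variables $x_e\ge0$, and a variable $y_g\ge0$ for each node $g$. At an input node, set $y_g$ equal to the corresponding variable or constant. At an OR gate, require $y_g$ to be at most the sum of its inputs. At an AND gate, require it to be at most each input. At a permanent gate with inputs $g_{ij}$, add variables $0\le z_{ij}\le y_{g_{ij}}$, and require all row and column sums of $z$ to equal $y_g$. Set the output variable to $1$, and let $P$ be the projection onto $x$. Every accepted graph lies in $P$: use the values of the gates, and a permutation matrix or the zero matrix at each permanent gate.

Now take any solution, and evaluate the circuit on $G_U$. At a gate $g$ with value $0$, the number $y_g$ is at most the sum of $y$ over the incoming wires with value $0$. This is clear for AND and OR. At a permanent gate, Birkhoff's theorem writes $z$ as a non-negative combination of permutation matrices with total weight $y_g$, and each of these uses a wire with value $0$. An input node with value $0$ has $y_g\le x(\delta(U))$. The output has value $0$, so induction gives $1\le S^h\,x(\delta(U))$.
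\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:circuit}]
A point $x\le G_U$ has $x(\delta(U))\le0$. So the polyhedron of Lemma~\ref{lem:sim} is separating, and Theorem~\ref{thm:lp} applies.
\end{proof}

\subsection{Projection lower bounds}

This subsection is independent of the Main Lemma. It is the only place where we use the following theorem from a recent preprint. We need the case $\rho=1/2$.

\begin{theorem*}[OpenAI~\cite{OAI}]
There is $c>0$ such that, for each fixed $0<\rho<1$ and all sufficiently large even $n$, we have $\rkpsd(\cross-1+\rho)\ge2^{cn}$.
\end{theorem*}

\begin{theorem}[Shift amplification + OpenAI's lower bound]\label{thm:proj}
If a monotone circuit with permanent gates, of size $S$ and depth $h$, computes the Boolean function $\PM_n$ or $\HC_n$, then $S^h\ge2^{\Omega(n)}$. In particular, if a monotone projection of $\perm_m$, simple or affine, agrees with $\PM_n$ or $\HC_n$ on all $0/1$ inputs, then $m\ge2^{\Omega(n)}$.
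\end{theorem}

The proof rests on the next lemma. Polynomials of degree $o(n)$ were applied to the same matrix, for a different purpose, by Kaniewski, Lee and de Wolf~\cite{KLW}.

\begin{lemma}[Shift amplification]\label{lem:amp}
There is a constant $C$ such that, for all integers $1\le j\le n/C$,
\[
\rkpsd(\cross-\tfrac12)\le(n/j)^{C\sqrt{jn}}\,\rkpsd(\cross-4^{-j}).
\]
\end{lemma}

\begin{proof}
Put $\eps=4^{-j}$ and $W(x)=\prod_{i=1}^j(1+x/i)$. We first construct a polynomial $g$ of degree $O(\sqrt{jn})$ with $g(0)=1$ and $|g|\le W^{-3}$ on $[1,n]$. For each power of two $z$ with $1\le z<n$, let $T$ be the Chebyshev polynomial of degree $m=\lceil\sqrt{n/z}\,\rceil$, and put
\[
g_z(x)=T\Bigl(\frac{n+z-2x}{n-z}\Bigr)\Big/T\Bigl(\frac{n+z}{n-z}\Bigr).
\]
The denominator is at least $\frac12\bigl(\frac{\sqrt n+\sqrt z}{\sqrt n-\sqrt z}\bigr)^m\ge e^2/2$. So $g_z(0)=1$, and $|g_z|$ is at most $1$ on $[0,n]$ and at most $1/e$ on $[z,n]$. Let $g=\prod_zg_z^{\lceil3\ln W(2z)\rceil}$. Every $x\in[1,n]$ lies in some $[z,2z]$, which gives the required bound on $|g|$. Since $\sum_zz^{-1/2}\ln(1+2z/i)=O(i^{-1/2})$, the degree of $g$ is $O(\sqrt n\sum_{i\le j}i^{-1/2})=O(\sqrt{jn})$.

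For $0\le i\le j$ put
\[
f_i(x)=g(x-i)\prod_{0\le i'\le j,\ i'\ne i}\frac{x-i'}{i-i'}.
\]
On $\{0,\dots,j\}$ this is the indicator of $i$. For $x\in[j+1,n]$, the product is at most $W(x-i)^2$ in absolute value, so $|f_i(x)|\le1/W(x-i)$. In particular, on this interval $|f_i|\le1/(j+1)$ and $|f_0|\le2^{-j}$. Define the polynomial $R$ by
\begin{equation}\label{eq:amp}
x-\tfrac12=\frac{x-\eps}{2\eps}\,f_0(x)^2+\sum_{i=1}^j(i-\tfrac12)f_i(x)^2+R(x).
\end{equation}
Then $R$ vanishes at $0,1,\dots,j$, and $R(x)\ge x-\frac12-\frac x2-\frac12\ge0$ on $[j+1,n]$. So $R=\binom x{j+1}R'$ for a polynomial $R'$ that is non-negative on $[j+1,n]$. By the Markov--Luk\'acs theorem~\cite[Theorem~1.21.1]{Sze}, $R'$ has one of the forms
\[
\sigma^2+(x-j-1)(n-x)\sigma'^2\qquad\text{or}\qquad(x-j-1)\sigma^2+(n-x)\sigma'^2,
\]
where $\sigma,\sigma'$ are real polynomials of degree at most $\deg R'$. Note that $\binom x{j+1}(x-j-1)=(j+2)\binom x{j+2}$. Thus $R$ is a sum of two terms, each a square times $\binom x{j+1}$ or $\binom x{j+2}$, and possibly times $n-x$.

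Now substitute $x=\cross$ in~\eqref{eq:amp}. We have
\[
\binom{\cross(U,M)}{i}=\sum_{A,B}\one[A\subseteq U,\ B\cap U=\emptyset]\cdot\one[M\text{ matches }A\text{ onto }B],
\]
summed over pairs of disjoint $i$-sets $A,B$. So $\rk_+\binom{\cross}{i}\le\binom ni^2$. It follows that a polynomial in $\cross$ of degree $O(\sqrt{jn})$ has rank at most $(n/j)^{O(\sqrt{jn})}$, and the same bound holds for the positive semidefinite rank of its entrywise square. Also $n-\cross=\sum_e(2-\one[e\in\delta(U)])\,\one[e\in M]$ has non-negative rank at most $n^2$. The right side of~\eqref{eq:amp} is a sum of $j+3$ entrywise products of boundedly many such matrices, and the first product has the additional factor $\cross-\eps$. Subadditivity and submultiplicativity finish the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:proj}]
Take $j=\lfloor\beta n\rfloor$, where $\beta>0$ is a constant so small that the factor in Lemma~\ref{lem:amp} is at most $2^{cn/2}$. Then $\rk_+(\cross-4^{-j})\ge\rkpsd(\cross-4^{-j})\ge2^{cn/2}$. If $S^h>4^j$, we are done. Otherwise $x(\delta(U))-4^{-j}$ is non-negative on the polyhedron of Lemma~\ref{lem:sim}. By (Y), $\rk_+(\cross-4^{-j})=O(S+n^2)$, and so $S\ge2^{\Omega(n)}$. Finally, a monotone affine projection of $\perm_m$ is a circuit of depth $3$ and size $O(m^2n^2)$.
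\end{proof}

\section{Open questions}\label{sec:open}

The exponent $1/3$ in the Main Lemma comes from three factors of about $N$. There are $O(N)$ clouds, each has size $O(tN)$, and $t$ is about $N\log n$. We do not believe it is optimal.

\begin{open}
Do monotone linear programs for $\PM_n$ require size $2^{\Omega(n)}$? Can one at least reach $\exp(\Omega(\sqrt n))$, as Rao~\cite{Rao} does for ordinary monotone circuits?
\end{open}

Lemma~\ref{lem:amp} handles semidefinite factorizations as long as $\eps$ is at most exponentially small. Our switching lemma, which is what removes the restriction on $\eps$, applies only to scalar factors.

\begin{open}
Is $\min_{0<\eps\le1}\rkpsd(\cross-\eps)$ superpolynomial in $n$?
\end{open}

Finally, \cite{OP} also defines \emph{strong} gates, in which the input may occur in the constraint matrix. These are the gates needed for interpolation of Lov\'asz--Schrijver proofs, and our results do not cover them.

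\begin{open}
Prove a superpolynomial lower bound for circuits of strong monotone linear programming gates.
\end{open}

\end{document}
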